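\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\bits}{\{\pm1\}}
\newcommand{\AC}{\mathsf{AC}^0}
\newcommand{\Ex}{\mathop{\mathbf{E}}}
\newcommand{\Prx}{\mathop{\mathbf{Pr}}}
\newcommand{\pE}{\widetilde{\mathbf{E}}}
\newcommand{\lE}{\mathbb{E}}
\newcommand{\lP}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\sens}{\operatorname{sens}}
\newcommand{\bad}{\operatorname{bad}}
\newcommand{\Dn}{\operatorname{Down}}
\newcommand{\Up}{\operatorname{Up}}
\newcommand{\opt}{\mathrm{opt}}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\pf}{\pi_{\mathrm{fail}}}
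\newcommand{\calL}{\mathcal{L}}
\newcommand{\calK}{\mathcal{K}}

\title{Learning $\AC$ in Quasipolynomial Time\\ under Every $\AC$-Samplable Distribution}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Polynomial-size constant-depth circuits can be learned in quasipolynomial time under the uniform distribution. For arbitrary distributions the best known running time, even at depth three, is the $2^{(1-c)n}$ of Chen, Fatehpuria, Patel and Servedio \cite{CFPS26}.

We show that quasipolynomial time suffices, at every constant depth, under \emph{every distribution that a constant-depth circuit can sample}. The learner is not told the sampler and never sees its random bits, and the labels may be arbitrary. If the target class and the sampler have depth $d$ and size $S$, our algorithm achieves error $\opt+\varepsilon$ in time
\[
\exp\big(\log(S/\varepsilon)^{O(d)}\big).
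\]
Under these distributions, regression over any fixed feature space needs $2^{\Omega(\sqrt n)}$ features even for conjunctions. One consequence of our result is that every encryption scheme whose encryption and decryption are both in $\AC$, whether secret-key or public-key, can be broken in quasipolynomial time.

The algorithm is a sum-of-squares relaxation of empirical risk minimization. Its analysis rests on an extension theorem, which carries a pseudo-distribution from a sparse random sample to the whole cube of hidden seeds, and on a local proof that constant-depth circuits have low sensitivity. The fully distribution-free problem remains open.
\end{abstract}

\section{Introduction}\label{sec:intro}

For over three decades, constant-depth circuits have been the standard example of a rich class of Boolean functions that can nevertheless be learned. Linial, Mansour and Nisan \cite{LMN93} showed that a circuit of depth $d$ and size $s$ is close to a polynomial of degree $(\log s)^{O(d)}$, and so can be learned from uniformly distributed examples in time $\exp((\log s)^{O(d)})$. If factoring is subexponentially hard then this is optimal up to the constant in the $O(d)$ \cite{Kha93}.

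Little of this survives once the examples are allowed to be correlated. Under arbitrary distributions, polynomial-size DNF formulas can be learned in time $2^{\tilde O(n^{1/3})}$ \cite{KS04}, but at depth three nothing subexponential is known. Servedio and Tan \cite{ST17} gave algorithms running in time $2^{n-n/\mathrm{polylog}(n)}$ at every constant depth. Chen, Fatehpuria, Patel and Servedio \cite{CFPS26} recently reached $2^{n-\Omega(n/\gamma)}$ for depth-three circuits of size $n^\gamma$. The question behind all of this work is which of the two regimes is the typical one. Do correlations among the input bits make constant-depth circuits exponentially hard to learn, or only hard for the methods we have?

\medskip
\noindent{\bf Prior work: fixed feature spaces.}
The algorithms just mentioned choose a feature space before seeing any data, and then fit a linear function or a halfspace. This template cannot go much further in the distribution-free setting, since for every $\delta>0$ there are $\AC$ functions of sign-rank $\exp(\Omega(n^{1-\delta}))$ \cite{SW19}.

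A second line of work keeps the template and enlarges the family of distributions for which low-degree polynomials suffice. This family includes product distributions and small mixtures of them \cite{FJS91,BOW10}, distributions with bounded independence \cite{Bra10}, and, by recent work of Chandrasekaran, Gaitonde, Moitra and Vasilyan \cite{CGMV26} and of Feng, Yang, Yu and Zhang \cite{FYYZ26}, various graphical models with weak correlations. But a single hidden variable is enough to defeat every fixed feature space (Proposition~\ref{prop:fixed}).

\subsection{Our main result: quasipolynomial time for all shallow samplers}

We ask only that the process generating the data be of the same kind as the function labeling it.

\begin{definition}
A distribution on $\bits^n$ is \emph{$(d,S,\eta)$-samplable} if it is within total variation distance $\eta$ of $G(x)$, where $G:\bits^m\to\bits^n$ is a circuit of depth at most $d$ and size at most $S$, and the \emph{seed} $x$ is uniform.
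\end{definition}

\begin{theorem}\label{thm:main}
For every constant $d\ge1$ there are a constant $C$ and a randomized algorithm with the following guarantee. Let $2\le n\le s\le S$ and $0<\varepsilon<1$, and put
\[
L=\lceil\log(S/\varepsilon)\rceil+C,\qquad \eta=\varepsilon^2(sL)^{-C\log s}.
\]
The algorithm receives these numbers and independent examples from a distribution on $\bits^n\times\bits$ whose marginal on $\bits^n$ is $(d,S,\eta)$-samplable. It runs in time
\[
\exp\big(L^{O(d)}\big)
\]
and with probability at least $9/10$ outputs a hypothesis of error at most $\opt+\varepsilon$. Here $\opt$ is the least error of a circuit of depth $d$ and size $s$.
\end{theorem}

The sampler is unknown, it may depend on the target, and it may be a one-way function. Up to the constant in the $O(d)$, the running time is that of \cite{LMN93} for the uniform distribution. To our knowledge no $2^{o(n)}$-time algorithm was known for this family of distributions, even for noiseless depth-three targets.

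The family contains mixtures of polynomially many product distributions, hidden Markov models with polynomially many states, and the outputs of local pseudorandom generators. More generally, it contains every distribution whose coordinates are decision trees of polylogarithmic depth in polynomially many independent bits. Section~\ref{sec:consequences} works out the case of hidden Markov models. It also shows that \emph{no encryption scheme with encryption and decryption in $\AC$ has more than quasipolynomial security}.

\begin{remark}
Theorem~\ref{thm:main} is not distribution-free, and it is stated for random examples and not for the mistake-bound model. It is therefore incomparable with the theorem of \cite{CFPS26}, and it leaves open whether depth-three circuits can be learned in time $2^{o(n)}$ under all distributions. The proof works unchanged if the seed is only $L^{O(d)}$-wise independent. The simplest case we cannot handle is the uniform distribution over a good low-density parity-check code, which $\AC$ cannot sample \cite{LV12}. The algorithm itself makes sense for every distribution, and we know of none on which it fails.
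\end{remark}

\medskip
\noindent{\bf The central tool: extending a pseudo-distribution from a sample to the cube.}
Our algorithm optimizes over a sum-of-squares relaxation \cite{Las01,Par00} of the set of labelings that circuits induce on the sample. A solution assigns ``pseudo-values'' to the gates at the sample points and nowhere else. The hidden seeds of these points are far apart, whereas the structure of $\AC$ is visible only by comparing nearby inputs. Theorem~\ref{thm:extension} bridges the gap: every solution induces consistent local distributions for \emph{noisy} evaluations at all points of the seed cube.

\medskip
\noindent{\bf The warmup.}
Local distributions support only arguments that inspect few values at a time, and we do not know how to run the switching lemma under that restriction. Section~\ref{sec:warmup} gives a substitute. It shows that an OR of insensitive functions is insensitive on all but an exponentially small fraction of inputs, by a counting argument confined to a ball of radius two.

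\medskip
\noindent{\bf The full result.}
Section~\ref{sec:full} combines the two tools to show that every solution of the relaxation is close to a low-degree polynomial \emph{in the hidden seeds}. So the relaxation cannot overfit, although the algorithm never finds the features that explain why.

\section{Technical Overview}\label{sec:overview}

\subsection{Why the seeds are needed only in the analysis}

Let $y^i=G(x^i)$, for $i\in[N]$, be the sample. If $f$ is in $\AC$ then so is $f\circ G$, and by \cite{LMN93} the vector $(f(y^i))_i$ is close to the space $V$ of low-degree polynomials evaluated at $x^1,\dots,x^N$. We cannot regress onto $V$ because we do not know the seeds. It is enough, though, to have a tractable convex set $\calK\subseteq[-1,1]^N$ that contains all these vectors and is itself close to $V$. Such a set has small Rademacher complexity, so minimizing empirical error over it generalizes. This route from relaxations to learning is familiar; see Barak and Moitra \cite{BM16} and the connection with refutation in \cite{Vad17,KL18}. Our task is to show that the sum-of-squares relaxation stays close to $V$.

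\subsection{The extension theorem (Theorem~\ref{thm:extension})}

Suppose $z_i\in\bits$ is the value of some gate at $x^i$. Compute the empirical Fourier coefficients of $z$ and damp level $k$ by $\rho^k$. The result $h$ is a natural guess for the average of the gate over a noisy copy of each point. If $h$ took values in $[-1,1]$ we could treat it as the bias of a coin. It does not, and products of many such functions may have enormous norm.

We therefore regard $h$ as a multiplication operator on low-degree polynomials, and truncate after each multiplication. This operator is bounded, because the sample preserves the norms of low-degree polynomials. A Schur multiplier argument, of the standard kind described in \cite{Pis01}, shows that it also preserves exponential decay of the Fourier spectrum, with only an \emph{additive} loss in the decay length. So the truncations discard almost nothing, even in long products, and the operators almost commute. Bounded commuting operators behave like bounded random variables, and this gives the local distributions.

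\subsection{The warmup: sensitivity of an OR}

For an OR of many functions, let $\phi(x)$ be the index of the first one that is true at $x$. Few moves from $x$ increase $\phi$, since each such move must falsify that one function. By symmetry, few moves decrease $\phi$ on average; this is the idea behind Boppana's bound for DNF \cite{Bop97}. To obtain a tail bound, we show that a point with many decreasing moves has many lower neighbors with almost as many. Each of those neighbors is charged only a few times, so the probability drops by a constant factor with every increment. Sensitivity tails were known from coding arguments and random restrictions \cite{PPZ99,GSTW16}. What we need from the present proof is its locality.

\subsection{The full result}

An insensitive function can be recovered by a majority vote over noisy copies of its input \cite{GNSTW16}. We prove that the same holds for the pseudo-values of each gate. Break every OR into a balanced binary tree and move upward. If both children of a node can be recovered, then the OR of the two votes is a provisional decoder for the node. The warmup shows that this decoder is insensitive. That lets us replace it by a single vote for the node itself, so decoders do not grow. The error grows by a polynomial factor at each of $O(d\log S)$ levels, which the exponential tail absorbs.

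\section{Preliminaries}\label{sec:prelims}

\subsection{The learning model}

We use agnostic PAC learning from random examples. The error of $h$ is $\Prx[h(y)\ne b]$ for a fresh example $(y,b)$. The running time covers both training and one evaluation of the hypothesis. Logarithms are to base two, and $+1$ means true.

\subsection{Circuits and their nodes}

Circuits have AND and OR gates of unbounded fan-in and free negations. Size counts gates and inputs. By De Morgan's laws we may assume that every gate is an OR of \emph{literals}, where a literal is a gate or an input, possibly negated.

We replace each gate by a balanced binary tree of ORs whose leaves are its literals, repeating the literal if there is only one. The \emph{nodes} of the circuit are its inputs and the binary ORs. A non-input node $g$ has two children $g^0,g^1$, each a node or a negated node. Its \emph{level} $\ell(g)$ is the depth of the gate it came from, and inputs have level $0$. The \emph{subtree} of $g$ is the part of that gate's tree rooted at $g$. The leaves of the subtree have level less than $\ell(g)$.

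\subsection{Fourier notation}

We view $\bits^m$ as a group under coordinatewise multiplication, with identity $\one$, and write $\chi_\alpha(x)=\prod_{k\in\alpha}x_k$. A sequence $x^1,\dots,x^N$ is \emph{$K$-balanced} if
\[
\Big|\frac1N\sum_i\chi_\alpha(x^i)\Big|\le2^{-K}\qquad\text{whenever }1\le|\alpha|\le K.
\]
Throughout, $M\ge5$ is an odd integer. A \emph{noise vector} $e\in\bits^m$ has independent coordinates, each equal to $-1$ with probability $1/M$. Thus $\Ex\chi_\alpha(e)=\rho^{|\alpha|}$ with $\rho=1-2/M$.

\subsection{Pseudo-expectations and local distributions}

Polynomials in $\pm1$ variables are reduced using $z^2=1$. A \emph{pseudo-expectation of degree $2K$} is a linear functional $\pE$ on polynomials of degree at most $2K$, such that $\pE1=1$ and $\pE p^2\ge0$ whenever $\deg p\le K$. On polynomials of degree at most $K$, the form $\pE[pp']$ is a semi-inner product.

An \emph{$r$-local distribution} \cite{SA90} is a linear functional $\lE$ on polynomials of degree at most $r$, such that $\lE1=1$ and $\lE$ is nonnegative on the indicator of every conjunction of at most $r$ literals. It is then nonnegative on every nonnegative function computed by a decision tree of depth at most $r$. A \emph{test} is a function with values in $[-1,1]$ computed by a decision tree of depth at most $r/2$. The coefficients of a test have total absolute value at most $2^r$. We write $\lP$ for $\lE$ applied to an indicator.

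The union bound remains valid as long as a shallow tree can name an event that occurs.

\begin{lemma}\label{lem:union}
Let $\Phi,\Psi_1,\dots,\Psi_w$ be $\{0,1\}$-valued tests. Suppose that at every accepting leaf of $\Phi$, the answers read so far force some $\Psi_c$ to equal $1$. Then $\lE\Phi\le\sum_c\lE\Psi_c$.
\end{lemma}
\begin{proof}
Sorting the accepting leaves by such a $c$ gives $\Phi=\sum_c\Phi_c$. Each $\Psi_c-\Phi_c$ is nonnegative and has depth at most $r$.
\end{proof}

\section{Extending a Pseudo-Distribution from a Sample to the Cube}\label{sec:extension}

In this section $r$ is an integer that is at least $4M$, at least $\log(m+1)$, and larger than a suitable absolute constant. Put
\[
K=r^{14},\qquad\delta=2^{-r}.
\]
We are given a $K$-balanced sequence $x^1,\dots,x^N\in\bits^m$, a pseudo-expectation $\pE$ of degree $2K$, and a finite set of nodes. For each node $g$ and each $i\in[N]$, the symbol $z_{g,i}$ denotes either a variable of $\pE$ or a constant $\pm1$.

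We introduce two kinds of new $\pm1$ variables:
\begin{itemize}
\item a \emph{root variable} $R_g$ for each node $g$;
\item a \emph{probe} $A_{g,u,l}$ for each node $g$, location $u\in\bits^m$ and index $l\in[2M]$.
\end{itemize}
One should picture a random sample point $x$. Then $R_g$ is the value of $g$ at $x$, and $A_{g,u,l}$ is the value of $g$ at $xue$ for a fresh noise vector $e$, multiplied by an independent sign of mean $1/4$. The \emph{decoded value} of $g$ at $u$ is
\[
F_g(u)=\operatorname{Maj}(A_{g,u,1},\dots,A_{g,u,M}).
\]
If a test $\Phi$ reads only probes, its \emph{translate} $\Phi^u$ reads $A_{g,uu',l}$ wherever $\Phi$ reads $A_{g,u',l}$. We write $\approx$ for equality up to $\delta$.

\begin{theorem}\label{thm:extension}
There is an $r$-local distribution $\lE$ on the root variables and the probes with the following properties.
\begin{enumerate}
\item[(E1)] If a test $\Phi$ reads only root variables, then $\lE\Phi\approx\frac1N\sum_i\pE\,\Phi((z_{g,i})_g)$.
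\item[(E2)] If a test $\Phi$ reads only probes, then $\lE\Phi^u\approx\lE\Phi$ for every $u$.
\item[(E3)] If a test $\Phi$ reads only probes other than $A_{g,\one,l}$, then
$\lE[A_{g,\one,l}\Phi]\approx\frac14\Ex_e\lE[R_g\Phi^e]$.
\item[(E4)] Suppose $z_{g,i}=\vartheta\chi_\alpha(x^i)$ for all $i$, where $|\alpha|\le1$ and $\vartheta$ is a fixed variable or the constant $1$. Then $\lP[F_g(u)\ne\chi_\alpha(u)R_g]\le\exp(-M/128)+\delta$ for every $u$.
\item[(E5)] For every node $g$ there is a real polynomial $p$ of degree at most $K$ with
\[
\frac1N\sum_i\big(\pE z_{g,i}-p(x^i)\big)^2\le4\,\lP[R_g\ne F_g(\one)]+\delta.
\]
\end{enumerate}
\end{theorem}

The rest of the section proves the theorem. We use three Fourier cutoffs,
\[
D=r^9,\qquad D_1=r^{12},\qquad D_2=D_1+2D.
\]
At most $2^{r^{10}}$ subsets of $[m]$ have size at most $D$, and at most $2^{2r^{13}}$ have size at most $D_2$. Let $\zeta=2^{2r^{13}-K}$. Every polynomial to which we apply $\pE$ will have degree $O(r^3)$, well below $K$.

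\subsection{Multiplying by a smoothed sample function}

A \emph{vector} is a sum $v=\sum_\alpha v_\alpha\chi_\alpha$ whose coefficients $v_\alpha$ are polynomials in the variables of $\pE$. Its \emph{degree} is the largest $|\alpha|$ that appears, and $v^{\le D}$ is its truncation to degree $D$. Put $\langle v,w\rangle=\sum_\alpha\pE[v_\alpha w_\alpha]$.

For $N$-tuples of polynomials put $\langle v,w\rangle_N=\frac1N\sum_i\pE[v_iw_i]$. A vector $v$ gives the tuple $(v(x^i))_i$, and a node gives the tuple $z_g=(z_{g,i})_i$. Entrywise multiplication by $z_g$ preserves $\|\cdot\|_N$. Since the sample is balanced, vectors of degree at most $D_2$ satisfy
\begin{equation}\label{eq:embed}
|\langle v,w\rangle_N-\langle v,w\rangle|\le2^{-K}\sum_{\alpha,\beta}\|v_\alpha\|\,\|w_\beta\|\le\zeta\|v\|\,\|w\|.
\end{equation}

Let $\hat z_g(\gamma)=\frac1N\sum_iz_{g,i}\chi_\gamma(x^i)$. If $v$ has degree at most $D$, then
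\begin{equation}\label{eq:bessel}
\sum_{|\alpha|\le D_2}\pE\Big(\sum_\beta\hat z_g(\alpha\triangle\beta)v_\beta\Big)^2\le(1+\zeta)^2\|v\|^2.
\end{equation}
Indeed, let $w$ be the vector whose coefficients are the inner sums. Then $\|w\|^2=\langle z_gv,w\rangle_N$, which is at most $(1+\zeta)\|v\|\,\|w\|$ by Cauchy--Schwarz and \eqref{eq:embed}.

To track the decay of the spectrum, define for $\lambda>0$
\[
\|v\|_{(\lambda)}^2=\sum_\alpha(1+1/\lambda)^{|\alpha|}\,\pE v_\alpha^2,
\qquad\text{and let}\qquad
\kappa=\frac{\rho^2}{1-\rho^2}\le r.
\]

\begin{lemma}\label{lem:schur}
Let $v$ have degree at most $D$, let $g$ be a node and let $u\in\bits^m$. Define a vector $w$ of degree at most $D_1+D$ by
\[
w_\alpha=\sum_\beta\rho^{|\alpha\triangle\beta|}\chi_{\alpha\triangle\beta}(u)\,\hat z_g(\alpha\triangle\beta)\,v_\beta .
\]
Then $\|w\|_{(\lambda+\kappa)}\le(1+\zeta)\|v\|_{(\lambda)}$ for every $\lambda>0$.
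\end{lemma}

\begin{proof}
The factor $\chi_{\alpha\triangle\beta}(u)=\chi_\alpha(u)\chi_\beta(u)$ only changes signs of coefficients, so assume $u=\one$. Let $c=(1+\frac1{\lambda+\kappa})^{1/2}$ and $c'=(1+\frac1\lambda)^{-1/2}$. From $\rho^2=\kappa/(1+\kappa)$ we get
\[
1-\rho^2c^2=\frac{\lambda}{(1+\kappa)(\lambda+\kappa)},\qquad
1-\rho^2c'^2=\frac{1+\kappa+\lambda}{(1+\kappa)(1+\lambda)},
\]
and the product of these two numbers is $(cc')^2(1-\rho^2)^2$. Consider the unit vectors
\[
p_0=p'_0=(1,0),\qquad p_1=\big(\rho c,\sqrt{1-\rho^2c^2}\big),\qquad p'_1=\big(\rho c',\sqrt{1-\rho^2c'^2}\big)
\]
in $\mathbb R^2$. They satisfy $p_1\cdot p_0'=\rho c$, $p_0\cdot p_1'=\rho c'$ and $p_1\cdot p_1'=cc'$. Taking tensor products over the $m$ coordinates gives unit vectors $p_\alpha,p'_\beta$ with
\[
p_\alpha\cdot p'_\beta=c^{|\alpha|}c'^{|\beta|}\rho^{|\alpha\triangle\beta|}.
\]
Put $v'_\beta=c'^{-|\beta|}v_\beta$, so that $\|v'\|=\|v\|_{(\lambda)}$. Then
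\[
c^{|\alpha|}w_\alpha=\sum_kp_\alpha(k)\sum_\beta\hat z_g(\alpha\triangle\beta)\,p'_\beta(k)v'_\beta .
\]
Apply Cauchy--Schwarz to the sum over $k$, and then \eqref{eq:bessel} for each $k$:
\[
\|w\|_{(\lambda+\kappa)}^2\le\sum_k\sum_\alpha\pE\Big(\sum_\beta\hat z_g(\alpha\triangle\beta)p'_\beta(k)v'_\beta\Big)^2
\le(1+\zeta)^2\sum_{k,\beta}p'_\beta(k)^2\,\pE v_\beta'^2=(1+\zeta)^2\|v'\|^2.\qedhere
\]
\end{proof}

\subsection{Truncated products almost commute}

A \emph{letter} is a pair $q=(g,u)$. For letters $q$ and words $W$ define
\[
h_q=\sum_{|\gamma|\le D_1}\rho^{|\gamma|}\chi_\gamma(u)\hat z_g(\gamma)\chi_\gamma,
\qquad v_{\text{empty word}}=1,\qquad v_{qW}=(h_qv_W)^{\le D}.
\]

\begin{lemma}\label{lem:leak}
Every word $W$ of length $t\le r^3$ has $\|v_W\|\le\|v_W\|_{((t+1)\kappa)}\le2^t$. If $t<r^3$, then also $\|h_qv_W-v_{qW}\|\le2^{-r^4}$ for every letter $q$.
\end{lemma}

\begin{proof}
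Let $w$ be the vector of Lemma~\ref{lem:schur} for $v=v_W$ and the letter $q$. Since $D_1\ge2D$, we have $w^{\le D}=v_{qW}$. The first claim follows by induction on $t$.

With $\lambda=(t+2)\kappa\le2r^4$, the same lemma gives
\[
\|w-v_{qW}\|\le(1+1/\lambda)^{-D/2}\,2^{t+1}\le2^{-r^5/4+r^3}.
\]
Next, $w-h_qv_W$ is a truncation of $h'v_W$, where $h'$ is defined like $h_q$ but with the range $D_1<|\gamma|\le D_2$. Applying \eqref{eq:bessel} to each coefficient of $v_W$ separately,
\[
\|h'v_W\|\le\sum_\beta2\rho^{D_1}\|(v_W)_\beta\|\le2\cdot2^{-r^{11}}\cdot2^{r^{10}}\cdot2^{r^3}.
\]
The two bounds sum to less than $2^{-r^4}$.
\end{proof}

For a set $\Gamma$ of at most $r$ nodes, let $z_\Gamma=\prod_{g\in\Gamma}z_g$ and
\[
m_\Gamma(W,W')=\langle z_\Gamma v_W,v_{W'}\rangle_N .
\]
Write $m_\Gamma(W)$ when $W'$ is empty. Let $\delta_1=2^{-r^4/2}$.

\begin{lemma}\label{lem:commute}
If $|W|+|W'|\le r^3$ and $W''$ is any rearrangement of $WW'$, then $|m_\Gamma(W,W')-m_\Gamma(W'')|\le\delta_1$.
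\end{lemma}

\begin{proof}
Let $t=|W|+|W'|$. Consider the two moves
\[
(qW_1,W_2)\leftrightarrow(W_1,qW_2),\qquad (qW_1,q'W_2)\leftrightarrow(q'W_1,qW_2).
\]
If every leading letter involved in a move acted by exact multiplication, the move would not change $m_\Gamma$, because multiplication at a sample point is commutative. Passing to exact multiplication takes at most four replacements of the form $v_{qW_1}\to h_qv_{W_1}$. By Lemma~\ref{lem:leak} and \eqref{eq:embed}, each costs at most $4\cdot2^t2^{-r^4}$.

Write the first word backwards and then the second, with a marker between them. The first move shifts the marker, and the second swaps the two letters next to it. Bubble sort therefore connects any two arrangements in at most $5t^2$ moves. Finally, $80t^22^t2^{-r^4}\le\delta_1$.
\end{proof}

\subsection{The local distribution}

Introduce a commuting indeterminate $X_q$ for each letter. For a monomial $R^\Gamma X^W$ with $|\Gamma|\le r$ and $|W|\le r^3$, let $\calL(R^\Gamma X^W)$ be the average of $m_\Gamma$ over the rearrangements of $W$. Extend $\calL$ linearly, with $R_g^2=1$.

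Give a polynomial $P=\sum c_{\Gamma,W}R^\Gamma X^W$ the submultiplicative norm $\|P\|_*=\sum|c_{\Gamma,W}|2^{|W|}$. Lemma~\ref{lem:leak} and \eqref{eq:embed} give
\begin{equation}\label{eq:Lbound}
|\calL(P)|\le2\|P\|_*.
\end{equation}
Suppose $P$ involves at most $r$ root variables and has degree at most $r^3/2$ in the $X_q$. Let $\bar P$ be the tuple $\sum c_{\Gamma,W}z_\Gamma v_W$, with one fixed ordering of each $W$. Lemma~\ref{lem:commute} gives
\begin{equation}\label{eq:Lpsd}
\big|\calL(P^2)-\|\bar P\|_N^2\big|\le\delta_1\|P\|_*^2.
\end{equation}

Define $\lE_0$ on multilinear polynomials of degree at most $r$ in the root variables and probes by substituting $A_{g,u,l}\mapsto X_{(g,u)}/4$ and applying $\calL$. Then $\lE_01=1$.

\begin{lemma}\label{lem:positive}
$\lE_0$ is at least $-2^{-7r}$ on every conjunction of at most $r$ literals.
\end{lemma}

\begin{proof}
After the substitution, the conjunction becomes $2^{-t}\Psi\prod_{k\le t}(1+Y_k)$. Here $t\le r$, the factor $\Psi$ is a conjunction of root literals, and $Y_k=\pm X_{q_k}/4$. So $\Psi^2=\Psi$, $\|\Psi\|_*=1$ and $\|Y_k\|_*=1/2$.

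The Taylor coefficients of $\sqrt{1+y}$ have absolute value at most $1$. Hence the power series $\sqrt{1+Y_k}$ and its truncation $P_k$ to degree $10r$ have norm at most $2$, and they differ by at most $2^{-10r}$ in norm. With $Q=\prod_kP_k$ we obtain $\|Q\|_*\le2^r$ and
\[
\Big\|Q^2-\prod_k(1+Y_k)\Big\|_*\le2r4^r2^{-10r}.
\]
By \eqref{eq:Lbound}, and by \eqref{eq:Lpsd} with $P=\Psi Q$,
\[
\calL\Big(\Psi\prod_k(1+Y_k)\Big)\ge-\delta_14^r-4r2^{-8r}\ge-2^{-7r}.\qedhere
\]
\end{proof}

We remove the remaining negativity by the usual device of mixing in the uniform distribution, as in \cite{RS09}:
\[
\lE=(1-2^{-6r})\,\lE_0+2^{-6r}\,\lE_{\mathrm{uniform}}.
\]
By Lemma~\ref{lem:positive}, this is an $r$-local distribution. On each monomial it differs from $\lE_0$ by at most $2\cdot2^{-6r}$.

\begin{proof}[Proof of Theorem~\ref{thm:extension}]
For (E1)--(E4) it suffices to check the relevant identity for $\lE_0$ on monomials with error $2^{-6r}$, since the coefficients of a test have total absolute value at most $2^r$. Property (E1) is then exact by definition.

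For (E2), let $W^u$ be $W$ with all locations multiplied by $u$. Translation commutes with products and with truncation, so $v_{W^u}(x)=v_W(xu)$. In particular $v_{W^u}$ and $v_W$ have the same constant coefficient. By \eqref{eq:embed}, $m_\emptyset(W)$ is within $\zeta2^{|W|}$ of $\pE(v_W)_\emptyset$, which gives (E2).

For (E3), we have the exact identity
\[
\pE\big(v_{(g,\one)W}\big)_\emptyset=\sum_\alpha\rho^{|\alpha|}\,\pE\big[\hat z_g(\alpha)(v_W)_\alpha\big]=\Ex_e\,m_{\{g\}}(W^e).
\]
Combine it with \eqref{eq:embed} and Lemma~\ref{lem:commute}.

For (E4), let $q=(g,u)$ and $c=\rho^{|\alpha|}\chi_\alpha(u)$. Balance gives $h_q=c\vartheta\chi_\alpha+\vartheta h''$, where $h''$ has real coefficients of total absolute value at most $\zeta$. Induction on $t\le M$ shows that the word of $t$ copies of $q$ has a vector within $t2^t\zeta$ of $(c\vartheta\chi_\alpha)^t$. Since $\vartheta\chi_\alpha$ equals $z_g$ on the sample, the $M$ products $\chi_\alpha(u)R_gA_{g,u,l}$ have, up to this error, the moments of independent signs of mean $\rho^{|\alpha|}/4\ge1/8$. Now use Hoeffding's inequality.

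For (E5), let $P$ be the result of substituting $X_{(g,\one)}/4$ for the probes in $R_g-F_g(\one)$. Then $\bar P=z_g-v$ for a vector $v$ of degree at most $D$. Let $F^*$ be the majority of the probes $A_{g,\one,l}$ with $M<l\le2M$. We have
\[
\calL(P^2)=1-2\,\lE_0[R_gF_g(\one)]+\lE_0[F_g(\one)F^*].
\]
Passing to $\lE$, under which the last term is at most $1$, and using \eqref{eq:Lpsd}, we get
\[
\|z_g-v\|_N^2\le4\,\lP[R_g\ne F_g(\one)]+\delta.
\]
Take $p=\sum_\alpha\pE[v_\alpha]\chi_\alpha$ and use $(\pE w)^2\le\pE w^2$ at each sample point.
\end{proof}

\section{Warm-up: The Sensitivity of an OR, Locally}\label{sec:warmup}

Fix directions $e_1,\dots,e_M\in\bits^m$, not necessarily distinct. Let $\Omega$ consist of $\one$, the points $e_l$ and the points $e_le_{l'}$, so that $|\Omega|\le M^2$. Write
\[
\sens(f,u)=\#\{l:f(ue_l)\ne f(u)\}.
\]
For a function $\phi$ with values in $\mathbb N\cup\{\infty\}$, write
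\[
\Dn(u)=\{l:\phi(ue_l)<\phi(u)\},\qquad\Up(u)=\{l:\phi(ue_l)>\phi(u)\}.
\]

\begin{lemma}\label{lem:comb}
Let $j,k\ge1$ be integers and $a=4jk$. Let $I\subset\mathbb N$ be finite, and for $\tau\in I$ let $f_\tau:\Omega\to\bits$ have sensitivity at most $k$ at each of $\one,e_1,\dots,e_M$. Let $\phi(u)=\min\{\tau\in I:f_\tau(u)=1\}$, with $\min\emptyset=\infty$. Then:
\begin{enumerate}
\item[(a)] $|\Up(\one)|\le k$.
\item[(b)] If $1\le h\le j$ and $|\Dn(\one)|\ge4ah$, then at least $a$ directions $l\in\Dn(\one)$ have $|\Dn(e_l)|\ge4a(h-1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $\Up(\one)$ is nonempty then $\phi(\one)$ is finite, and every direction in $\Up(\one)$ flips $f_{\phi(\one)}$. This gives (a).

For (b), take $B\subseteq\Dn(\one)$ of size exactly $4ah$, and put $\tau_l=\phi(e_l)$ for $l\in B$. Then $f_{\tau_l}(e_l)=1$ and $f_{\tau_l}(\one)=-1$, so each value occurs at most $k$ times among the $\tau_l$.

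For $l,l'\in B$, say that $l$ \emph{spoils} $l'$ if $f_{\tau_{l'}}(e_{l'}e_l)=-1$. Each $l'$ is spoiled by at most $k$ directions, so there are at most $k|B|\le a^2$ spoiling pairs. Consider the $2a$ members of $B$ with the largest values $\tau_l$. At least $a$ of them spoil at most $a$ members each. Let $l$ be one of these.

At least $|B|-2a-k$ members $l'$ have $\tau_{l'}<\tau_l$. At least $|B|-3a-k\ge4a(h-1)$ of them are not spoiled by $l$. Each such $l'$ satisfies $\phi(e_le_{l'})\le\tau_{l'}<\phi(e_l)$, and so lies in $\Dn(e_l)$.
\end{proof}

Here is how the lemma applies to ordinary functions on the cube. Center $\Omega$ at a uniformly random point, and suppose for the moment that the hypothesis of the lemma always holds. Let $\pi_h=\Prx[|\Dn(\one)|\ge4ah]$. Moving the center along $e_l$ preserves its distribution, so
\begin{align*}
a\pi_h&\le\sum_l\Prx\big[l\in\Dn(\one),\ |\Dn(e_l)|\ge4a(h-1)\big]\\
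&=\sum_l\Prx\big[l\in\Up(\one),\ |\Dn(\one)|\ge4a(h-1)\big]\le k\pi_{h-1}.
\end{align*}
Thus $\pi_j\le2^{-j}$. The sensitive directions of $\bigvee_\tau f_\tau$ lie either all in $\Dn(\one)$ or all in $\Up(\one)$. So the OR has sensitivity at most $4aj=16j^2k$ except with probability $2^{-j}$, whatever its fan-in. The next section repeats this calculation inside a local distribution.

\section{Learning $\AC$ in Time $\exp(\log(S/\varepsilon)^{O(d)})$}\label{sec:full}

\subsection{The algorithm and its parameters}\label{sec:alg}

We first build a universal circuit $U(\theta,y)$. It has $d$ layers of $s$ slots, followed by one output slot. Slot $w$ computes $\bigvee_c(\theta_{w,c}\wedge c)$, where $c$ ranges over the literals of $y$ and of the slots in earlier layers. Every circuit of depth $d$ and size $s$ equals $U(\theta,\cdot)$ for some $\theta$. The depth of $U$ is $2d+2$, and its fan-in is at most $t_0=2(d+1)s$. Set
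\[
j=L^3,\qquad k_\ell=j(16j^2)^\ell,\qquad M=4k_{3d+3}+1,\qquad r=M^7,\qquad K=r^{14},\qquad N=2^{K^2},
\]
\[
\Lambda=(t_0M^5)^{(2d+3)\lceil\log t_0\rceil},\qquad\eta_0=\frac{\varepsilon^2}{10^5\Lambda}.
\]
Then $K=L^{O(d)}$. For $C$ large enough in terms of $d$, we have $\eta\le\eta_0/2$ and
\begin{equation}\label{eq:params}
(2SM^5)^{d\lceil\log2S\rceil}\,2^{-j}\le2^{-j/2}\le\eta_0,
\end{equation}
because $\log M=O(d\log L)$, so that $\log(1/\eta_0)$ and the logarithm of the first factor are both $O_d(L^2)$. The hypotheses of Section~\ref{sec:extension} hold too, since $m\le S$.

\medskip
\noindent{\bf The relaxation.}
Given $y^1,\dots,y^N$, take one $\pm1$ variable for each coordinate of $\theta$. Take also a variable $z_{g,i}$ for each non-input node $g$ of $U$ and each $i\in[N]$. For an input node, $z_{g,i}$ denotes the corresponding coordinate of $\theta$, or the corresponding constant bit of $y^i$. Negating a node negates its symbols. The \emph{defect} of a non-input node is
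\[
\frac1N\sum_i\pE\,\mathbf 1\big[z_{g,i}\ne z_{g^0,i}\vee z_{g^1,i}\big].
\]
A pseudo-expectation of degree $2K$ is \emph{feasible} if every defect is at most $\eta_0$. Let $\calK\subseteq[-1,1]^N$ be the set of vectors $(\pE z_{\mathrm{out},i})_i$ over all feasible $\pE$. It contains the vector of values of every circuit of depth $d$ and size $s$.

The feasible set is a bounded semidefinite region in dimension $2^{O(K^3)}$. Mix a true evaluation with the uniform distribution, giving the latter weight $\eta_0/2$. The region contains a ball of radius $\eta_02^{-O(K^3)}$ around this point. So the ellipsoid method \cite{GLS88} finds a point of $\calK$ that maximizes a given average $\frac2N\sum_{i\le N/2}b^iv_i$ to within $\varepsilon/100$, in time $2^{O(K^3)}=\exp(L^{O(d)})$.

\medskip
\noindent{\bf One round of the learner.}
Draw $N$ examples $(y^i,b^i)$. Choose a uniform index $i^*>N/2$, and a uniform threshold $\sigma$ from a grid of spacing at most $\varepsilon/100$ in $[-1,1]$. The resulting hypothesis $h$ handles an input $y$ as follows.
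\begin{enumerate}
\item Replace $y^{i^*}$ by $y$.
\item Find $v\in\calK$ maximizing $\frac2N\sum_{i\le N/2}b^iv_i$ to within $\varepsilon/100$.
\item Output $+1$ if $v_{i^*}\ge\sigma$, and $-1$ otherwise.
\end{enumerate}
The learner performs $O(1/\varepsilon)$ rounds, and returns the hypothesis that does best on fresh examples.

\subsection{Every node can be decoded}\label{sec:decode}

For the analysis, couple each example with a uniform seed $x^i$ so that $\Prx[y^i\ne G(x^i)]\le\eta$, independently over $i$. Call the sample \emph{good} if the seeds are $K$-balanced and $y^i\ne G(x^i)$ for at most an $\eta_0$ fraction of the indices. By Hoeffding's inequality and a union bound over at most $2^{rK}$ characters, the sample is good except with probability $\varepsilon/100$.

\begin{proposition}\label{prop:close}
Suppose the sample is good. Then for every $v\in\calK$ there is a polynomial $p$ of degree at most $K$ with $\frac1N\sum_i(v_i-p(x^i))^2\le(\varepsilon/100)^2$.
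\end{proposition}

Fix a good sample and a feasible $\pE$. Compose $G$ with $U$, inserting between them a layer of fan-in-one gates that copy the outputs of $G$ to the inputs $y$ of $U$. The composed circuit has depth at most $3d+3$, and its inputs are the seed bits and $\theta$.

For a node $g$ of $G$, let $z_{g,i}$ be its true value on $x^i$. These nodes have defect $0$. The copying nodes carry the bits of $y^i$, so they have defect at most $\eta_0$, as do the nodes of $U$.

Apply Theorem~\ref{thm:extension} to the composed circuit. For a negated node, negate $R_g$ and $F_g$. For a non-input node put
\[
F'_g(u)=F_{g^0}(u)\vee F_{g^1}(u).
\]
Let $e_1,\dots,e_M$ be independent noise vectors. From now on $\lP$ also averages over them, and sensitivity is measured along them. Let $\bad(g)$ be the largest of
\[
\lP[R_g\ne F_g(\one)],\qquad\lP[\sens(F_g,\one)>k_{\ell(g)}],\qquad\lP[F_g(\one)\ne F'_g(\one)],
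\]
where the third is omitted for inputs.

\begin{lemma}\label{lem:base}
Every input node has $\bad(g)\le2^{-j}$.
\end{lemma}

\begin{proof}
Property (E4) applies, with $|\alpha|=1$ for a seed bit and $\alpha=\emptyset$ for a coordinate of $\theta$. Except with probability $(M+1)(\exp(-M/128)+\delta)$, we have $F_g(u)=\chi_\alpha(u)R_g$ at all of $\one,e_1,\dots,e_M$. In that case $\sens(F_g,\one)$ is the number of $l$ with $\chi_\alpha(e_l)=-1$. This exceeds $k_0=j$ with probability at most $\binom M{j+1}M^{-j-1}\le1/(j+1)!$. Since $M\ge j^2$ and $j$ is large, the total is at most $2^{-j}$.
\end{proof}

\begin{lemma}\label{lem:step}
Let $g$ be a non-input node whose subtree has $t$ leaves, and let $\nu\ge2^{-j}$. Suppose the defect of $g$ is at most $\nu$, and every other node in the subtree, leaves included, has $\bad\le\nu$. Then $\bad(g)\le tM^5\nu$.
\end{lemma}

\begin{proof}
Write $F'=F'_g$, $\ell=\ell(g)$, $k=k_{\ell-1}$ and $a=4jk$, so that $k_\ell=4aj$. Let $c_1,\dots,c_t$ be the leaves from left to right. Note that $\delta$ and $\exp(-M/128)$ are both at most $\nu$.

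\medskip
\noindent{\bf Step 1: A local audit.}
Define $\phi(u)=\infty$ if $F'(u)=-1$. Otherwise walk down from $g$, moving to the left child if its decoded value at $u$ is $1$ and to the right child if not. Let $\phi(u)$ be the index of the leaf reached. Thus $\phi(u)$ reads only probes at location $u$.

The \emph{audit} computes $\phi$ on the set $\Omega$ of Section~\ref{sec:warmup}. Let $I$ be the set of finite values found. For each $\tau\in I$ the audit checks that
\begin{itemize}
\item $F_{g'}(u)=F'_{g'}(u)$ for all $u\in\Omega$ and all nodes $g'$ strictly between $g$ and $c_\tau$;
\item $F_{c_\tau}$ has sensitivity at most $k$ at each of $\one,e_1,\dots,e_M$.
\end{itemize}
For fixed directions the audit reads $O(M^5\log t)\le M^6$ probes. So the audit, like every other event in this proof, is a test.

There are at most $2tM^2$ possible checks. By (E2), each fails with probability at most $\nu+\delta$. Lemma~\ref{lem:union} bounds the probability that the audit fails by
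\[
\pf\le4tM^2\nu.
\]

Suppose the audit passes, and let $u\in\Omega$. If $\phi(u)$ is finite, the walk always moves to a true child, so $F_{c_{\phi(u)}}(u)=1$. Conversely, suppose $\tau\in I$ and $F_{c_\tau}(u)=1$. Then all nodes on the path to $c_\tau$ are true at $u$, so the walk either follows that path or leaves it to the left. Hence
\[
\phi(u)=\min\{\tau\in I:F_{c_\tau}(u)=1\},
\]
and Lemma~\ref{lem:comb} applies.

\medskip
\noindent{\bf Step 2: $F'$ is insensitive.}
Let $\pi_h=\lP[|\Dn(\one)|\ge4ah]$. For $1\le h\le j$, use Lemma~\ref{lem:comb}(b), then (E2) with translation by $e_l$, and then Lemma~\ref{lem:comb}(a):
\begin{align*}
a(\pi_h-\pf)&\le\sum_l\lP\big[l\in\Dn(\one),\ |\Dn(e_l)|\ge4a(h-1)\big]\\
&\le\sum_l\lP\big[l\in\Up(\one),\ |\Dn(\one)|\ge4a(h-1)\big]+M\delta\\
&\le k\pi_{h-1}+M\pf+M\delta .
\end{align*}
So $\pi_h\le\frac12\pi_{h-1}+M(\pf+\delta)$, and $\pi_j\le2^{-j}+2M(\pf+\delta)$. Since $F'(u)=1$ exactly when $\phi(u)$ is finite,
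\begin{equation}\label{eq:sensF}
\lP[\sens(F',\one)>k_\ell]\le\pi_j+\pf\le12tM^3\nu.
\end{equation}

\medskip
\noindent{\bf Step 3: $F_g$ agrees with $F'$.}
By (E1) and the bounds on the two children,
\begin{equation}\label{eq:rootF}
\lP[R_g\ne F'(\one)]\le(\nu+\delta)+2\nu\le4\nu.
\end{equation}
Let $\Phi$ be a test of depth at most $M^6$ that reads only probes other than $A_{g,\one,l}$. Apply (E3), then \eqref{eq:rootF}, then (E2) with translation by $e$. This gives
\begin{equation}\label{eq:swap}
\Big|\lE[A_{g,\one,l}\Phi]-\tfrac14\Ex_e\lE[F'(e)\Phi]\Big|\le\delta+2\nu+\delta\le4\nu.
\end{equation}

Let $\xi_1,\dots,\xi_M$ be independent signs of mean $1/4$. Consider the event $F_g(\one)\ne F'(\one)$, and replace the votes $A_{g,\one,l}$ in $F_g(\one)$ by $\xi_lF'(e_l)$, one at a time. When the other $\xi$'s and $e$'s are fixed, the indicator of the event is an affine function of the $l$th vote. Its slope is a test that does not read $A_{g,\one,l}$, because $F'$ reads only probes of the children. By \eqref{eq:swap}, each replacement changes the probability by at most $4\nu$.

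After all replacements, suppose $\sens(F',\one)\le k_\ell\le M/4$. Over the choice of the $\xi_l$, the votes are independent and have average correlation at least $1/8$ with $F'(\one)$. So their majority is wrong with probability at most $\exp(-M/128)$. With \eqref{eq:sensF},
\[
\lP[F_g(\one)\ne F'(\one)]\le4M\nu+12tM^3\nu+\nu\le13tM^3\nu.
\]
Together with \eqref{eq:rootF}, this gives $\lP[R_g\ne F_g(\one)]\le14tM^3\nu$. Finally, (E2) and a union bound over $\one,e_1,\dots,e_M$ give
\[
\lP[\sens(F_g,\one)>k_\ell]\le12tM^3\nu+(M+1)(13tM^3\nu+\delta).
\]
All three bounds are at most $tM^5\nu$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:close}]
We induct on the height of a node. The gates of $G$ have fan-in at most $2S$, and its nodes have height at most $d\lceil\log2S\rceil$ and defect $0$. By Lemmas~\ref{lem:base} and~\ref{lem:step} and by \eqref{eq:params}, they have $\bad\le\eta_0$.

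Above them, and above the inputs $\theta$, lie at most $(2d+3)\lceil\log t_0\rceil$ further layers of nodes. These have defect at most $\eta_0$ and subtrees with at most $t_0$ leaves. Hence the output has $\bad\le\Lambda\eta_0=\varepsilon^2/10^5$. Now apply (E5), noting that $4\varepsilon^2/10^5+\delta\le\varepsilon^2/10^4$.
\end{proof}

\subsection{Concluding the proof of Theorem~\ref{thm:main}}

Consider one round, and let $(y,b)$ be a fresh example. Putting it in position $i^*$ yields an i.i.d.\ sample that is independent of $i^*$. So, up to an error of $\varepsilon/50$ from the grid,
\[
\Ex[b\,h(y)]=\Ex\Big[\frac2N\sum_{i>N/2}b^iv_i\Big],
\]
where $v$ is computed from an i.i.d.\ sample. Since $\calK$ contains the values of the best circuit,
\[
\Ex\Big[\frac2N\sum_{i\le N/2}b^iv_i\Big]\ge1-2\,\opt-\varepsilon/100.
\]

Permuting the sample permutes the coordinates of $\calK$. Exchange examples $i$ and $i+N/2$ with probability $1/2$, independently for each $i$. This shows that the average over the first half exceeds the average over the second half, in expectation, by at most
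\[
2\Ex\sup_{v\in\calK}\frac1N\sum_i\omega_ib^iv_i ,
\]
where $\omega_1,\dots,\omega_{N/2}$ are independent uniform signs and $\omega_{i+N/2}=-\omega_i$.

Fix a good sample. Give $\mathbb R^N$ the normalized Euclidean norm. Let $V\subseteq\mathbb R^N$ consist of the evaluations at the seeds of polynomials of degree at most $K$, and let $\Pi$ be the orthogonal projection onto $V$. By Proposition~\ref{prop:close}, the supremum is at most $\|\Pi(\omega b)\|+\varepsilon/100$. The covariance matrix of $\omega b$ has operator norm $2$, so
\[
\Ex_\omega\|\Pi(\omega b)\|^2\le\frac{2\dim V}N\le2^{1+rK-K^2}\le(\varepsilon/100)^2.
\]
Allowing for samples that are not good, the expected excess is at most $6\varepsilon/100$. The expected error of $h$ is therefore at most $\opt+\varepsilon/10$.

By Markov's inequality, a round produces error at most $\opt+\varepsilon/2$ with probability at least $\varepsilon/4$. With probability $19/20$, one of the $O(1/\varepsilon)$ rounds does so. With probability $19/20$, a further $\poly(1/\varepsilon)$ examples estimate all the errors to within $\varepsilon/4$. The selected hypothesis then has error at most $\opt+\varepsilon$, and the total time is $\exp(L^{O(d)})$. \qed

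\section{Consequences}\label{sec:consequences}

\subsection{Encryption in $\AC$}

Encryption by itself can be performed even in $\mathsf{NC}^0$ under standard assumptions \cite{AIK06}. The next corollary limits what is possible when decryption must be shallow too.

\begin{corollary}
Consider a randomized bit-encryption scheme with arbitrary key generation. Suppose that for every key, encryption (as a function of the message and the coins) and decryption are circuits of depth $d$ and size $S$. Suppose also that a uniform message is decrypted correctly with probability at least $1/2+\varepsilon$. Then there is an attack that sees only random plaintext--ciphertext pairs and runs in time $\exp(\log(S/\varepsilon)^{O(d)})$. With probability $9/10$, it outputs a program that decrypts a fresh ciphertext correctly with probability at least $1/2+\varepsilon/2$.
\end{corollary}

\begin{proof}
Fix the key. The ciphertext of a uniform message is $(d,S,0)$-samplable. With the message as the label, $\opt\le1/2-\varepsilon$. Apply Theorem~\ref{thm:main} with accuracy $\varepsilon/2$.
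\end{proof}

In the public-key case the attacker can generate the pairs without help.

\subsection{Hidden Markov models}

\begin{corollary}
Circuits of constant depth and size $s\ge n$ can be agnostically learned in time $\exp(\mathrm{polylog}(s/\varepsilon))$ under the output distribution of any unknown hidden Markov model with $n$ binary observations and at most $s$ states. The transition and emission probabilities may be arbitrary and may vary with time.
\end{corollary}

\begin{proof}
Sample the hidden states by bisection. Draw the middle state first. Then draw the middle state of each remaining interval, conditioned on the states already drawn next to that interval. Finally draw the observations. Give each of these $2n$ draws its own block of $B$ seed bits.

Rounding the probabilities costs at most $2ns2^{-B}$ in total variation. Each observation depends on at most $\log n+2$ blocks, so the sampler has depth two and size $2^{O(B\log n)}$. Taking $B=O(\log^3(s/\varepsilon))$, with a large enough constant, meets the tolerance $\eta$ of Theorem~\ref{thm:main}.
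\end{proof}

\subsection{Fixed features do not suffice}

We finish by showing that Theorem~\ref{thm:main} cannot be obtained by approximating the target in a fixed feature space. The argument is an instance of Sherstov's pattern matrix method \cite{She11}. The only additional point is that the hard distribution is samplable.

\begin{proposition}\label{prop:fixed}
There is a constant $c>0$ such that the following holds for every large power of two $n$. Let $V$ be a space of real functions on $\bits^{2n}$ with $\dim V\le2^{c\sqrt n}$. Then there are a conjunction $f$ and a $(2,\poly(n),0)$-samplable distribution $\mu$ such that $\Ex_\mu(f-g)^2\ge c$ for every $g\in V$.
\end{proposition}

\begin{proof}
Here conjunctions take values in $\{0,1\}$. A polynomial within $1/10$ of $(1-p)^n$ at all $p\in\{0,1/n,\dots,1\}$ must have degree greater than some $\ell=\Omega(\sqrt n)$ \cite{NS94}. By duality there is a function $\omega$ on this grid that is orthogonal to polynomials of degree $\ell$ and satisfies
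\[
\sum_p|\omega(p)|=1,\qquad\sum_p\omega(p)(1-p)^n\ge1/10.
\]

Group the coordinates in pairs. Let $a$ choose one of the four literals from each pair, and let $f_a$ be the conjunction of the chosen literals. Under $\mu_{a,p}$, the chosen literals are independently false with probability $p$, and the other coordinates are uniform. Let $\psi_a$ be the density of $\sum_p\omega(p)\mu_{a,p}$ with respect to the uniform distribution. Then $\langle\psi_a,f_a\rangle\ge1/10$.

The Fourier coefficients of $\psi_a$ have absolute value at most $1$, and they vanish except on sets of more than $\ell$ chosen coordinates. For uniform $a$, distinct coefficients are uncorrelated. Hence $\Ex_a\langle\psi_a,g\rangle^2\le2^{-\ell}\|g\|^2$ for every $g$. So for some $a$, the projection of $\psi_a$ onto $V$ has squared norm at most $2^{-\ell}\dim V$. This is $o(1)$ if $c$ is small.

Let $\mu$ give weight $\lceil n|\omega(p)|\rceil/4n$ to each $\mu_{a,p}$. Give the remaining weight, at least $1/4$, to the uniform distribution $\mu_{a,1/2}$. This mixture has an exact sampler in which every output depends on $O(\log n)$ seed bits.

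If some $g\in V$ had $\Ex_\mu(f_a-g)^2<c$, then $\|g\|\le2$, and
\[
1/10\le|\langle\psi_a,f_a-g\rangle|+|\langle\psi_a,g\rangle|\le4\sqrt c+o(1).
\]
This is false for small $c$.
\end{proof}

\end{document}
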